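\documentclass[leqno,12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\ve}{\varepsilon}
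\newcommand{\isomto}{\stackrel{\simeq}{\longrightarrow}}
\def\sn{\smallskip\noindent}

\title{On the torsion of zero-cycles\\ on abelian varieties over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $n$-torsion of the Chow group of $0$-cycles is finite,
for every $n$, for abelian varieties and products of curves of any dimension
with split semistable reduction over a $p$-adic field.
The same holds for a variety with good reduction
if the Chow group of $1$-cycles on its special fiber has finite rank.
We also prove that the Somekawa $K$-group of three or more such abelian
varieties is the sum of a finite group and a uniquely divisible group.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth projective geometrically connected variety
over a finite extension $K$ of $\Q_p$.
Inside the Chow group $\CH_0(X)$ we have the subgroup $A_0(X)$ of classes
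of degree $0$, and the kernel $T(X)$ of the Albanese map
$A_0(X)\to\Alb_X(K)$.
The quotient $\CH_0(X)/T(X)$ is described by Mattuck's theorem \cite{Mat55}.
Two basic finiteness questions remain: are the cokernel $\CH_0(X)/n$
and the kernel $\CH_0(X)[n]$ of multiplication by $n$ finite?
(See the surveys \cite{CT95}, \cite{CT11}.)
This paper is about the kernel.
For surfaces it is finite, as a consequence of the Merkurjev--Suslin theorem
\cite{CSS83}. That argument is confined to cycles of codimension $2$.
Our main result applies in every dimension.

\begin{theorem*}[Thm.\ \ref{thm:main}]
Let $X$ be one of the following:

\sn
$\mathrm{(a)}$ an abelian variety with split semistable reduction;

\sn
$\mathrm{(b)}$ a product of curves with $K$-rational points
whose Jacobians have split semistable reduction;

\sn
$\mathrm{(c)}$ the generic fiber of a smooth projective $\O_K$-scheme
whose special fiber $Y$ satisfies $\dim\CH_1(Y)\otimes\Q<\infty$.

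\sn
Then $\CH_0(X)[n]$ is finite for every $n\ge1$. More precisely,
$$
  T(X)\simeq \Phi\oplus D\oplus\bigoplus_{\ell}(\Q_\ell/\Z_\ell)^{\oplus r_\ell},
$$
where $\Phi$ is finite, $D$ is a $\Q$-vector space,
and $r_\ell$ is finite for every prime $\ell$, including $\ell=p$.
\end{theorem*}

The condition in (c) is expected to hold for all $Y$,
as a part of Bass's finite generation conjecture.
Soul\'e \cite{Sou84} proved it for abelian varieties, products of curves
and Fermat hypersurfaces. We are not able to remove it,
nor to treat general varieties with bad reduction.

For a product of curves, $T(X)$ is a sum of Somekawa $K$-groups
$K(K;A_1,\ldots,A_r)$ with $r\ge2$ (\cite{Som90}, \cite{RS00}).
The second theorem says that all the divisible torsion sits in the
summands with $r=2$.

\begin{theorem*}[Thm.\ \ref{thm:som}]
Let $A_1,\ldots,A_r$ be abelian varieties over $K$
with split semistable reduction, and let $r\ge3$.
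Then $K(K;A_1,\ldots,A_r)$ is the direct sum of a finite group and
a $\Q$-vector space.
\end{theorem*}

This is an analogue of Sivitskii's theorem \cite{Siv85}
that the Milnor $K$-group $K_r^M(K)$ is uniquely divisible for $r\ge 3$.
For arbitrary reduction it remains true with ``finite''
replaced by ``of finite exponent'' (Cor.\ \ref{cor:any}).
Two known examples show the limits of such statements.
The whole torsion subgroup of $\CH_0(X)$ can be infinite for a surface
(Asakura--Saito \cite{AS07}), and for cycles of positive dimension
even the $n$-torsion can be infinite on a product of elliptic curves
(Rosenschon--Srinivas \cite{RoS07}).

Earlier work in higher dimension concerns the cokernel.
Saito and Sato \cite{SS10} treated $n$ prime to $p$.
At $p$, Raskind and Spie\ss\ \cite{RS00} treated products of curves
with split semi-ordinary Jacobians, and Gazaki and Leal \cite{GL22}
treated products of elliptic curves with at most one supersingular factor.
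For a product of two elliptic curves,
Hiranouchi and Hirayama \cite{HH13} computed the image of $T(X)/p^n$
in the \'etale cohomology of $X$, and Hiranouchi \cite{Hir26}
has recently shown that this cycle map need not be injective.

We use instead the cycle map of a model, one degree below the Chow group.
In Section \ref{sec:an} we show that motivic cohomology with finite
coefficients, in weights $\ge\dim X$, can be computed on the Berkovich space
of $X$. This tool is an analytic form of the base change conjecture of
Kerz, Esnault and Wittenberg (\cite{KEW16}, see also \cite{Lud18}).
It rests on a local-global principle for function fields;
for curves, principles of this kind are due to Harbater, Hartmann and Krashen
\cite{HHK14}.
In Section \ref{sec:cycle} we bound the torsion in the case of good reduction
by syntomic cohomology. We then pass to semistable abelian varieties
by uniformization, keeping track of the action of multiplication by $m$.
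The theorems are deduced in Section \ref{sec:zero}.
The Appendix contains an approximation lemma for Milnor $K$-groups
needed in Section \ref{sec:an}.

For a prime $\ell$ and an abelian group $H$, we write $H\{\ell\}$
for the $\ell$-primary torsion subgroup.
An $\ell$-primary group $H$ is \emph{cofinite} if $H[\ell]$ is finite.
Cofinite groups are stable under subquotients and extensions.
On them the functor $V(H):=\Hom(\Q_\ell,H)$ is exact,
with values in finite-dimensional $\Q_\ell$-vector spaces,
and $V(H)=0$ if and only if $H$ is finite.
We use the norm residue isomorphism theorem \cite{Voe11} freely.

\section{Berkovich spaces}
\label{sec:an}
Let $k$ be a field of characteristic $0$, complete with respect to
a nontrivial non-archimedean absolute value.
For a separated $k$-scheme $Z$ of finite type, let $Z^\an$ be its Berkovich
space \cite{Ber90}. Sheaves on $Z^\an$ are sheaves on the topological space.
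We have projections
$\pi:Z^\an_\et\to Z^\an$ and $\alpha:Z_\et\to Z_\Nis$.

A point $x\in Z^\an$ consists of a point $z\in Z$, its \emph{support},
and an absolute value on $\kappa(z)$, with completion $\cH(x)$.
Let $\O_x$ be the henselian local ring, ind-\'etale over $\O_{Z,z}$,
whose residue field is the algebraic closure of $\kappa(z)$ in $\cH(x)$.
This residue field is the henselization of the valued field $\kappa(z)$,
and it has the same absolute Galois group as $\cH(x)$.

To an \'etale $Z$-scheme $U$ attach the sheaf of local sections of
$U^\an\to Z^\an$. This functor is left exact, and it takes Nisnevich coverings
to epimorphisms by \cite{Ber93}, Thm.\ 3.4.1. It therefore extends to an exact
functor $\nu^*$ from sheaves on $Z_\Nis$ to sheaves on $Z^\an$, with stalks
$(\nu^*\cG)_x=\cG(\Spec\O_x)$.
For a bounded below complex $\cG$ of \'etale sheaves,
the natural map
\begin{equation}
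\label{eq:nu}
  \nu^*R\alpha_*\cG\isomto R\pi_*\cG^\an
\end{equation}
is an isomorphism, since both stalks at $x$ are the Galois cohomology
of $\cH(x)$ with coefficients in $\cG$ (\cite{Ber93}, Prop.\ 4.2.4).
Recall also that $\cG\mapsto\cG^\an$ commutes with proper direct images
of torsion complexes (\cite{Ber93}, Sect.\ 7.1).

Fix a prime $\ell$, which may be the residue characteristic of $k$,
and let $\mu$ be a tensor power of $\mu_\ell$.
Let $F/k$ be a finitely generated field, and $\iota:\Spec F\to Z$
a $k$-morphism to a projective $k$-scheme.
Define $F_x$ by $\Spec F_x=\Spec F\times_Z\Spec\O_x$, and put
$$
  \cR^t_Z:=\nu^*R^t(\alpha\iota)_*\mu,\qquad\text{so that}\quad
  (\cR^t_Z)_x=H^t(F_x,\mu).
$$

\begin{theorem}
\label{thm:lg}
Let $d$ be the transcendence degree of $F/k$. For $t>d$ we have
$H^t(F,\mu)\isomto H^0(Z^\an,\cR^t_Z)$ and $H^s(Z^\an,\cR^t_Z)=0$ for $s>0$.
In particular, $H^t(F,\mu)\to\prod_xH^t(F_x,\mu)$ is injective.
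\end{theorem}

We argue by induction on $d$, for all $k$ at once.
Since $R\iota_*\mu$ is a direct summand of the corresponding complex
for $F(\mu_\ell)$, we may assume $\mu_\ell\subset F$.
Then $H^t(F,\mu)\simeq K^M_t(F)/\ell$.
In the next two lemmas we make this assumption, and we assume the theorem
in transcendence degree $<d$.

\begin{lemma}
\label{lem:wa}
Let $x_1,\ldots,x_m\in Z^\an$ be distinct points whose supports
are not closed in $Z$. For $t\ge d$, the map
$H^t(F,\mu)\to\bigoplus_iH^t(F_{x_i},\mu)$ is surjective.
\end{lemma}
\begin{proof}
If $d=0$ the target is zero, so let $d\ge1$.
Given $\xi\in H^t(F_{x_1},\mu)$, we must find a class over $F$
equal to $\xi$ at $x_1$ and to $0$ at the other $x_i$.

We first reduce to the case where $\xi$ comes from $F$.
Replace $Z$ by the closure of the image of $\iota$.
The class $\xi$ comes from $\Spec F':=\Spec F\times_ZU$,
for an affine \'etale $Z$-scheme $U$ having a point $x_1'$ over $x_1$ with
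$\O_{x_1'}=\O_{x_1}$.
Embed $U$ as a dense open subscheme of a finite $Z$-scheme $Z'$.
Then $F'$ is finite \'etale over $F$, and
$F'\otimes_FF_{x_i}=\prod_{x'}F'_{x'}$, where $x'$ runs through the points
of $Z'^\an$ over $x_i$.
Suppose that a class over $F'$ equals $\xi$ at $x'_1$ and vanishes at
all the other points over $x_1,\ldots,x_m$. Then its corestriction to $F$
is as required. Treating each factor of $F'$ separately,
we may thus assume that $\xi\in H^t(F,\mu)$, $F_{x_1}\neq0$ and $m\ge2$.

Let $z_i$ be the support of $x_i$, and $R$ the semilocal ring of $Z$ at the $z_i$.
The $x_i$ give distinct multiplicative seminorms $|\ |_i$ on $R$.
We claim that there is $T\in R$ such that
$$
 |T|_1<1,\qquad |T|_i>1\ \ (i\ge2),\qquad
 T(z_i)\text{ is transcendental over }k\text{ for all }i.
$$
For $j\ge2$ choose $g\in R$ with $|g|_1\ne|g|_j$.
After adding a small constant, $g$ is a unit.
A constant multiple $g_j$ of a suitable power of $g^{\pm1}$ then satisfies
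$|g_j|_1<1<|g_j|_j$.
Let $\varpi\in k$ with $0<|\varpi|<1$. For large $N$, the terms of
$T=\sum_j\varpi^jg_j^N$ have pairwise distinct absolute values at each $x_i$,
so $T$ satisfies the inequalities.
The elements of $R$ algebraic over $k$ at $z_i$ form a proper $k$-subspace.
Choose $g'$ outside these $m$ subspaces and add to $T$
a general small multiple of $g'$. This proves the claim.

Now $k(T)\subset F$, and $x_i$ induces an absolute value on $k(T)$.
Let $k_i^h$ and $k_i$ be the henselization and the completion,
and $F_i$ the total ring of fractions of $F\otimes_{k(T)}k_i$.
Since $F/k(T)$ has transcendence degree $d-1<t$,
Lemma \ref{lem:cut} of the Appendix gives a class $\xi'\in H^t(F,\mu)$
equal to $\xi$ over $F_1$ and to $0$ over $F_i$ for $i\ge2$.
The field $k_i$ is a filtered union of smooth $k_i^h$-algebras,
each of which has a $k_i^h$-point by Hensel's lemma.
By specialization,
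$H^t(F\otimes_{k(T)}k_i^h,\mu)\to H^t(F_i,\mu)$ is injective.
Finally $\O_{x_i}$ contains $k_i^h$, so $F_{x_i}$ is an algebra over
$F\otimes_{k(T)}k_i^h$. Hence $\xi'$ is as required.
\end{proof}

\begin{lemma}
\label{lem:curve}
Suppose that $\iota$ factors through a morphism $f:Z'\to Z$ of projective
$k$-schemes with fibers of dimension $\le1$. Then
$\cR^t_Z\isomto Rf^\an_*\cR^t_{Z'}$ for $t>d$.
\end{lemma}
\begin{proof}
The spaces are compact Hausdorff. So the stalk of $R^sf^\an_*\cR^t_{Z'}$
at $x$ is $H^s(C,\cR^t_{Z'})$, where $C$ is the analytification of
$Z'\times_Z\Spec\cH(x)$. It vanishes for $s\ge2$, since $C$ has topological
dimension $\le 1$.

We show that it vanishes for $s=1$ and $t\ge d$.
Write $\cR$ for the restriction of $\cR^t_{Z'}$ to $C$,
and let $\xi\in H^1(C,\cR)$.
Every point of $C$ has a basis of affinoid neighborhoods,
and the boundary of each is a finite set of non-rigid points
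(\cite{Ber90}, Sect.\ 2.5 and Chap.\ 4).
Choose such affinoids $W_1,\ldots,W_N$, whose interiors cover $C$,
with $\xi|_{W_j}=0$. Let $\Sigma$ be the union of their boundaries, and let
$W'_j$ be $W_j$ with the interiors of $W_1,\ldots,W_{j-1}$ removed.
The closed sets $W'_j$ cover $C$ and meet each other only in $\Sigma$.
Hence in the exact sequence
$$
 0\to\cR\to\bigoplus_j\cR|_{W'_j}\to\mathcal Q\to0
$$
the sheaf $\mathcal Q$ is supported on $\Sigma$,
and $\xi$ comes from $H^0(C,\mathcal Q)$.
The points of $\Sigma$ have non-closed supports in $Z'$.
By Lemma \ref{lem:wa}, the stalks on $\Sigma\cap W'_j$ of a section of $\cR$
over $W'_j$ can be prescribed arbitrarily.
Thus $\bigoplus_jH^0(W'_j,\cR)\to H^0(C,\mathcal Q)$ is surjective,
and $\xi=0$.

By \eqref{eq:nu} and the compatibility with proper direct images,
there is a spectral sequence
$R^sf^\an_*\cR^t_{Z'}\Rightarrow\cR^{s+t}_Z$.
It reduces to exact sequences
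$$
 0\to R^1f^\an_*\cR^{t-1}_{Z'}\to\cR^t_Z\to f^\an_*\cR^t_{Z'}\to0,
$$
whose first term vanishes for $t>d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lg}]
For $f$ as in Lemma \ref{lem:curve}, the assertions for $Z$ and for $Z'$
are equivalent. So we may assume that $Z\subset\PP^N$ is integral,
dominated by $\Spec F$, and not contained in a coordinate hyperplane.
Let $g_1,\ldots,g_m$ be all the ratios of two homogeneous coordinates, and
$Z_s\subset Z\times(\PP^1)^s$ the closure of the graph of $(g_1,\ldots,g_s)$.
A geometric point of $Z_m$ is determined by the values of the $g_i$,
so $Z_m\to(\PP^1)^m$ is finite. Hence all the morphisms
$$
 Z\leftarrow Z_1\leftarrow\cdots\leftarrow Z_m\to(\PP^1)^m
 \to(\PP^1)^{m-1}\to\cdots\to\Spec k
$$
have fibers of dimension $\le1$. For $\Spec k$ the assertion is trivial.
\end{proof}

For a scheme $S$ smooth over a field or over $\O_K$,
let $\Z(w)$ be Bloch's cycle complex on $S_\Nis$, and $\Z(w)_\et$
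its \'etale sheafification. We write $H^i(S,\Z/n(w))$ and
$H^i_\et(S,\Z/n(w))$ for the two hypercohomology groups modulo $n$.
The Beilinson--Lichtenbaum theorem
(\cite{Voe11}; \cite{Gei04}, Thm.\ 1.2 and Cor.\ 4.4) says that
\begin{equation}
\label{eq:BL}
  \Z/n(w)\simeq\tau_{\le w}R\alpha_*\Z/n(w)_\et,
\end{equation}
and $\Z/n(w)_\et\simeq\mu_n^{\otimes w}$ if $n$ is invertible on $S$.
Over $k$ we thus have $\nu^*\Z/n(w)\simeq\tau_{\le w}R\pi_*\mu_n^{\otimes w}$.

\begin{corollary}
\label{cor:gaga}
Let $X$ be smooth and projective over $k$, and $w\ge\dim X$.
For all $i$ and $n$ we have
$H^i(X,\Z/n(w))\isomto H^i(X^\an,\tau_{\le w}R\pi_*\mu_n^{\otimes w})$.
\end{corollary}
\begin{proof}
We must show that $R\Gamma(X_\Nis,\cG)\to R\Gamma(X^\an,\nu^*\cG)$
is an isomorphism for $\cG=\Z/n(w)$. We may assume that $n=\ell$ is prime.
For $\cG=R\alpha_*\mu_\ell^{\otimes w}$ it is an isomorphism
by \eqref{eq:nu} and the properness of $X$.
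By \eqref{eq:BL}, it remains to treat
$\cG=R^t\alpha_*\mu_\ell^{\otimes w}$ for $t>w$.
This sheaf has a Gersten resolution \cite{BO74}.
Its $c$-th term is the direct sum, over the points
$\iota:\Spec\kappa(z)\to X$ of codimension $c$, of the acyclic sheaves
$R^{t-c}(\alpha\iota)_*\mu_\ell^{\otimes(w-c)}$.
Both cohomology theories commute with direct sums.
Since $t-c>\dim X-c$, Theorem \ref{thm:lg} applies to every summand.
\end{proof}

\begin{corollary}
\label{cor:res}
Let $\cX$ be a smooth projective $\O_K$-scheme with generic fiber $X$
and special fiber $Y$, and let $w\ge\dim X$.
If a class in $H^i(\cX,\Z/n(w))$ vanishes in
$H^i(Y_\Nis,\Z/n(w)_{\cX}|_Y)$, then it vanishes in $H^i(X,\Z/n(w))$.
\end{corollary}
\begin{proof}
For $U$ separated, \'etale and of finite type over $\cX$,
let $U_\eta\subset U_K^\an$ be the generic fiber of its formal completion.
It is the compact set of those $x$ for which $\Spec\cH(x)\to U$
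extends to the valuation ring of $\cH(x)$.
Let $\cI(U)$ be the Godement complex computing
$R\Gamma(U_\eta,\nu^*\Z/n(w))$.
This is a complex of presheaves, which receives a map from $\Z/n(w)$.

Let $U_1\subset U$ be open, and let $U'\to U$ be \'etale and an isomorphism
over $U\smallsetminus U_1$. Put $U'_1=U'\times_UU_1$.
The valuation rings of the fields $\cH(x)$ are henselian. Therefore the proper map
$U'_\eta\smallsetminus U'_{1,\eta}\to U_\eta\smallsetminus U_{1,\eta}$
is bijective and preserves the fields $\cH(x)$.
So it is a homeomorphism which identifies the two complexes
$\nu^*\Z/n(w)$.
The compactly supported cohomology of these two spaces computes the fibers of
$\cI(U')\to\cI(U'_1)$ and $\cI(U)\to\cI(U_1)$.
Thus $\cI$ satisfies Nisnevich excision. By \cite{MV99}, Sect.\ 3, Prop.\ 1.16,
its sheafification $\cI_\Nis$ satisfies
$$
  H^i(\cX_\Nis,\cI_\Nis)=H^i(\cI(\cX))=H^i(X^\an,\nu^*\Z/n(w)).
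$$
Since $\cI(U)=0$ when $U$ has empty special fiber,
$\cI_\Nis$ is supported on $Y$. Hence the map from $H^i(\cX,\Z/n(w))$
to this group factors through the restriction to $Y$.
Now apply Corollary \ref{cor:gaga}.
\end{proof}

\section{Cycle map}
\label{sec:cycle}
Let $K$ be a finite extension of $\Q_p$. Fix a prime $\ell$, possibly $p$,
and put $\Lambda:=\Q_\ell/\Z_\ell$.
The two corollaries above hold with coefficients in $\Lambda$,
by passing to the direct limit.
For a smooth projective variety $X$ of dimension $d$ over $K$ and $j\ge0$, put
$$
  H_{q,j}(X):=H^{2d+j-q}(X,\Lambda(d+j)).
$$
This group is zero for $q<0$. The coefficient sequence gives
\begin{equation}
\label{eq:coef}
  H_{0,0}(X)=\CH_0(X)\otimes\Lambda,\qquad
  H_{1,0}(X)\twoheadrightarrow\CH_0(X)\{\ell\}.
\end{equation}

First we consider \emph{good reduction}.
Let $\cX$ be a smooth projective $\O_K$-scheme with geometrically connected
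fibers $X$ and $Y$ of dimension $d$.
The complex $\Z/p^a(w)_\et$ is $W_a\Omega^w_{\log}[-w]$ on $Y$.
On $\cX$ it is the $p$-adic \'etale Tate twist of \cite{Sat07},
which is also the syntomic complex
(\cite{Gei04}, Thm.\ 1.3; \cite{BM23}, Sect.\ 5).
We use the following known facts, for $w\ge d$.

\sn
(F1) The groups $H^i_\et(\cX,\Z/\ell(w))$ and $H^i_\et(Y,\Z/\ell(w))$
are finite. We have $VH^i_\et(Y,\Lambda(w))=0$ unless $w=d$ and
$i\in\{2d,2d+1\}$, and $VH^{2d}_\et(Y,\Lambda(d))\simeq\Q_\ell$
by the degree map (\cite{CSS83}, Sect.\ 2; \cite{Sat07}, Thm.\ 10.1.1).

\sn
(F2) The complex $\tau_{>w}R\alpha_*\Lambda(w)_\et$ on $\cX$ restricts to the
corresponding complex on $Y$.
For $\ell\ne p$ this is clear on stalks. For $\ell=p$ it is the rigidity theorem
of \cite{AMMN22}, Thm.\ 5.2: the relative syntomic cohomology of weight $w$
of a henselian pair lies in degrees $\le w$.

\sn
(F3) We have $H^{d-a}(Y_\Nis,R^{d+1}\alpha_*\Lambda(d)_\et)=0$ for $a=2,3$.
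These are the Kato homology groups of $Y$ in degrees $2$ and $3$
(Colliot-Th\'el\`ene \cite{CT93} for $\ell\neq p$, Suwa \cite{Suw95} for $\ell=p$).

\sn
(F4) For $\ell\ne p$ we have $H^i_\et(\cX,\Lambda(w))=H^i_\et(Y,\Lambda(w))$.
For $\ell=p$ there is a natural exact sequence
$$
  H^{i-1}(X,\Omega^{<w}_{X/K})\to VH^i_\et(\cX,\Lambda(w))
  \to VH^i_\et(Y,\Lambda(w)).
$$
This is the Beilinson fiber square (\cite{AMMN22}, Thm.\ 6.17),
which is stated there with $\cX\otimes\Z/p$ in place of $Y$.
The two schemes have the same $\Q_p(w)$-cohomology, because Frobenius
acts on it by $p^w$ and a power of Frobenius factors through $Y$.

\begin{proposition}
\label{prop:good}
Let $q\in\{0,1\}$ and $j\ge0$, and put $i=2d+j-q$, $w=d+j$.
There is an exact sequence $0\to P\to H_{q,j}(X)\to Q$,
compatible with pull-back by \'etale endomorphisms of $\cX$, such that

\sn
$\mathrm{(i)}$ $P$ is a subquotient of $H^i_\et(\cX,\Lambda(w))$;

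\sn
$\mathrm{(ii)}$ if $j\ge1$, then $Q$ is a subgroup of $H^{i-1}_\et(Y,\Lambda(w-1))$;

\sn
$\mathrm{(iii)}$ if $j=0$, then $Q=0$ for $q=0$, and
$Q=\CH_1(Y)\otimes\Lambda$ for $q=1$.

\sn
In particular, $H_{q,j}(X)$ is cofinite if $(q,j)\ne(1,0)$,
or if $\CH_1(Y)$ has finite rank.
\end{proposition}
\begin{proof}
Consider the localization sequence (\cite{Gei04}, Sect.\ 3)
$$
 H^i(\cX,\Lambda(w))\to H^i(X,\Lambda(w))\to H^{i-1}(Y,\Lambda(w-1)).
$$
Let $P$ be the image of the first map and $Q$ the last term.
Then (iii) is clear. We claim that
\begin{equation}
\label{eq:van}
 H^{i-1}(Y_\Nis,\tau_{>w}R\alpha_*\Lambda(w)_\et)=0.
\end{equation}
The sheaves $R^t\alpha_*\Lambda(w)_\et$ on $Y$ vanish for $t>d+1$.
So the complex in \eqref{eq:van} is zero if $j\ge1$.
If $j=0$, the group is
$H^{d-2-q}(Y_\Nis,R^{d+1}\alpha_*\Lambda(d)_\et)$, which is zero by (F3).

By \eqref{eq:BL}, the vanishing \eqref{eq:van} for $(q,j-1)$ gives (ii).
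Next, let $\xi$ be in the kernel of the cycle map
$H^i(\cX,\Lambda(w))\to H^i_\et(\cX,\Lambda(w))$.
By \eqref{eq:BL} it comes from
$H^{i-1}(\cX_\Nis,\tau_{>w}R\alpha_*\Lambda(w)_\et)$.
By (F2) and \eqref{eq:van}, it vanishes in
$H^i(Y_\Nis,\Lambda(w)_\cX|_Y)$. By Corollary \ref{cor:res},
it vanishes on $X$. So $P$ is a quotient of the image of the cycle map,
which is (i).

The last assertion follows from (F1), and from the fact that
$L\otimes\Lambda$ is a quotient of $\Lambda^{\oplus r}$
for an abelian group $L$ of finite rank $r$.
\end{proof}

For the rest of this paper we fix an integer $m\ge2$ prime to $p$,
and write $[m]$ for multiplication by $m$ on a commutative group.

\begin{corollary}
\label{cor:good}
Let $B$ be an abelian variety of dimension $b\ge0$ with good reduction,
$q\in\{0,1\}$ and $j\ge0$. Then $H_{q,j}(B)$ is cofinite,
and every eigenvalue of $[m]^*$ on $VH_{q,j}(B)$ has the form
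$m^{2b-s}$ with $0\le s\le q+1-j$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:good} to the abelian scheme extending $B$.
By Soul\'e's theorem (\cite{Sou84}, Sect.\ 3), $\CH_1(Y)\otimes\Q$
has finite dimension and injects into the geometric $\ell'$-adic cohomology
of $Y$ in degree $2b-2$, for $\ell'\ne p$.
So $H_{q,j}(B)$ is cofinite, and $[m]^*$ acts on $\CH_1(Y)\otimes\Lambda$
by $m^{2b-2}$. This contributes $s=2$ when $(q,j)=(1,0)$.
By (F1), the \'etale cohomology of $Y$ contributes only $s=0$,
and only when $(q,j)=(0,0)$ or $(0,1)$.
The remaining term in (F4) is a quotient of $H^{2b+j-q-1}_{\mathrm{dR}}(B)$.
It contributes $s=q+1-j$, and is zero if this number is negative.
\end{proof}

Now we turn to \emph{split semistable reduction}.
Here we use the surjectivity in Corollary \ref{cor:gaga} as well as the injectivity,
and no model of the abelian variety is needed.

\begin{proposition}
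\label{prop:ss}
Let $A$ be an abelian variety of dimension $g$ with split semistable reduction,
and $q\in\{0,1\}$. Then $H_{q,0}(A)$ is cofinite,
and every eigenvalue of $[m]^*$ on $VH_{q,0}(A)$ has the form
$m^{2g-s}$ with $0\le s\le q+1$.
\end{proposition}
\begin{proof}
By Raynaud's uniformization (\cite{BL91}; \cite{Ber90}, Sect.\ 6.5),
$A^\an=G^\an/M$. Here $G$ is an extension of an abelian variety $B$
with good reduction by $\Gm^u$, and the lattice $M\simeq\Z^u$ in $G(K)$
acts freely and properly discontinuously on $G^\an$.
Put $b=\dim B=g-u$.
On any $K$-analytic space, write $\cF:=\tau_{\le g}R\pi_*\Lambda(g)$.
Its stalk at $x$ depends only on $\cH(x)$.
Hence $\cF$ is compatible with pull-back by closed immersions
and by local isomorphisms.

\sn
\emph{Step 1. The group $N_q:=H^{2g-q}_c(G^\an,\cF)$ is zero for $q<0$.
For $q\in\{0,1\}$ it is cofinite, and the eigenvalues of $[m]^*$ on $VN_q$
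have the form $m^{2b+u-\sigma}$ with $0\le\sigma\le q+1$.}

Let $\overline G:=G\times^{\Gm^u}(\PP^1)^u$.
It is a fiber product of $u$ projective line bundles over $B$,
and the boundary of $G$ consists of $2u$ smooth divisors.
The map $[m]$ extends to $\overline G$, and $[m]^*E=mE$
for each boundary divisor $E$.
Let $E^{(c)}$ be the disjoint union of the $c$-fold intersections of
boundary divisors, with $E^{(0)}=\overline G$.
The Mayer--Vietoris resolution for this closed covering of the boundary,
together with Corollary \ref{cor:gaga}, gives an $[m]^*$-equivariant
spectral sequence
$$
  E_1^{c,i}=H^i(E^{(c)},\Lambda(g))\Longrightarrow H^{c+i}_c(G^\an,\cF).
$$
A component of $E^{(c)}$ is a fiber product of $u-c$ projective line bundles
over $B$. By the projective bundle formula, its contribution to $E_1^{c,i}$
is a sum of groups $\zeta\cdot H^{i-2k}(B,\Lambda(g-k))$,
where $\zeta$ is a product of the classes of $k\le u-c$ zero sections.
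Note that $[m]^*\zeta=m^k\zeta$.
Let $c+i=2g-q$, and put $j=u-k\ge c$. Then
$$
  H^{i-2k}(B,\Lambda(g-k))=H_{q',j}(B),\qquad q':=q+c-j\le q.
$$
This is zero if $q'<0$. Otherwise, for $q\le1$, it is cofinite by
Corollary \ref{cor:good}, and the eigenvalues on the summand are
$m^k\cdot m^{2b-s}=m^{2b+u-(j+s)}$ with $0\le j+s\le q'+1\le q+1$.

\sn
\emph{Step 2. Descent along $M$.}

Put $M_\R=M\otimes\R$ and $W=(G^\an\times M_\R)/M$.
The map $W\to A^\an$ is an oriented bundle of real affine spaces of
dimension $u$. So
$$
  H^{i+u}_c(W,\cF)=H^i(A^\an,\cF)=H^i(A,\Lambda(g)).
$$
The endomorphism $([m],m)$ of $W$ lies over $[m]$,
and it is an orientation-preserving homeomorphism on the fibers.
It is therefore proper, and it induces $[m]^*$ on this group.
It also lies over multiplication by $m$ on the compact torus $M_\R/M$.
The map $W\to M_\R/M$ is a fiber bundle with fiber $G^\an$.
Its Leray spectral sequence shows that $H_{q,0}(A)$ has an equivariant
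filtration whose graded quotients are subquotients of
$$
  H^{u-e}(M,N_{q-e}),\qquad 0\le e\le q.
$$
These groups are cofinite by Step 1, as they are computed by a Koszul complex.
The endomorphism acts on them through $m:M\to M$ and
$[m]^*:N_{q-e}\to N_{q-e}$.

For $\lambda\in M$ we have $\lambda^*\circ[m]^*=[m]^*\circ(m\lambda)^*$.
So $[m]^*$ preserves the $M$-invariants of $VN_{q-e}$,
the $M$-invariants of the quotient by them, and so on.
This gives an $[m]^*$-stable filtration whose last quotient has no invariants,
and hence no cohomology, and whose other graded quotients $L$
are trivial $M$-modules.
On $H^{u-e}(M,L)=\Hom(\bigwedge^{u-e}M,L)$ the action is $m^{u-e}[m]^*$.
By Step 1 its eigenvalues are
$m^{u-e}\cdot m^{2b+u-\sigma}=m^{2g-(e+\sigma)}$ with $0\le e+\sigma\le q+1$.
\end{proof}

Since $[m]_*[m]^*=m^{2g}$ on $\CH_0(A)$, we obtain from \eqref{eq:coef}:

\begin{corollary}
\label{cor:weights}
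For $A$ as above, $\CH_0(A)\otimes\Lambda$ and $\CH_0(A)\{\ell\}$ are cofinite.
The eigenvalues of $[m]_*$ on $V(\CH_0(A)\otimes\Lambda)$ belong to $\{1,m\}$,
and those on $V(\CH_0(A)\{\ell\})$ belong to $\{1,m,m^2\}$.
\end{corollary}

\section{Zero-cycles}
\label{sec:zero}
We now let $\ell$ vary. By the theorem of Saito and Sato \cite{SS10},
combined with alterations (see \cite{CT11}, Sect.\ 3),
every smooth projective geometrically connected variety $X$ over $K$ satisfies
\begin{equation}
\label{eq:SS}
  A_0(X)/\ell\ \text{ is finite for $\ell\neq p$, and is zero for almost all }\ell.
\end{equation}

\begin{lemma}
\label{lem:grp}
Let $L$ be an abelian group.

\sn
$\mathrm{(i)}$ If $L\{\ell\}$ and $L\otimes\Q_\ell/\Z_\ell$ are cofinite,
then $L/\ell$ is finite.

\sn
$\mathrm{(ii)}$ If $L/\ell$ is finite, then $L\{\ell\}$ is the direct sum
of a finite group and a divisible group.

\sn
$\mathrm{(iii)}$ Assume that $L\otimes\Q/\Z=0$, and that $L/\ell$ is finite
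for all $\ell$ and zero for almost all $\ell$.
Then $L$ is the direct sum of a finite group and a divisible group.
\end{lemma}
\begin{proof}
There is an exact sequence
$0\to L\{\ell\}/\ell\to L/\ell\to(L\otimes\Q_\ell/\Z_\ell)[\ell]\to0$.
This gives (i). In (ii), choose a finite subgroup of $L\{\ell\}$ which maps onto
$L\{\ell\}/\ell$. If $\ell^a$ kills it, then $\ell^aL\{\ell\}$ is divisible
and of finite index, so it is a direct summand.
In (iii), the torsion subgroup is the sum of a finite group and
a divisible group by (ii), and the quotient by it is a $\Q$-vector space.
Such an extension splits.
\end{proof}

Let $A_1,\ldots,A_r$ be abelian varieties over $K$, and $A$ their product.
The Somekawa $K$-group $K(K;A_1,\ldots,A_r)$ is generated by multilinear symbols
$\{a_1,\ldots,a_r\}_{K'/K}$, with $K'/K$ finite and $a_i\in A_i(K')$,
subject to the projection formula and Weil reciprocity \cite{Som90}.
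These relations show that
$$
 \gamma:\CH_0(A)\to K(K;A_1,\ldots,A_r),\qquad
 [x]\mapsto\{x_1,\ldots,x_r\}_{\kappa(x)/K}
$$
is well defined and surjective, already on $A_0(A)$.
It satisfies $\gamma\circ[m]_*=m^r\gamma$.
For curves $C_1,\ldots,C_r$ with $K$-rational points and Jacobians $J_i$,
the analogous maps give an isomorphism (\cite{RS00}, Cor.\ 2.4.1)
\begin{equation}
\label{eq:RS}
 \CH_0(C_1\times\cdots\times C_r)\simeq
 \bigoplus_{I\subset\{1,\ldots,r\}}K(K;J_i,\ i\in I).
\end{equation}
The Albanese kernel is the sum of the terms with $\#I\ge2$.

\begin{theorem}
\label{thm:som}
Let $A_1,\ldots,A_r$ have split semistable reduction, with $r\ge2$.
Then $K(K;A_1,\ldots,A_r)$ is the direct sum of a finite group and a divisible
group with finite $n$-torsion for all $n$.
If $r\ge3$, the divisible group is a $\Q$-vector space.
\end{theorem}
\begin{proof}
Write $L=K(K;A_1,\ldots,A_r)$.
By Corollary \ref{cor:weights} and Lemma \ref{lem:grp} (i),
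$\CH_0(A)/\ell$ is finite for all $\ell$. Hence so is $L/\ell$,
and it is zero for almost all $\ell$ by \eqref{eq:SS}.
The divisible group $L\otimes\Lambda$ is a quotient of
$\CH_0(A)\otimes\Lambda$ on which $[m]_*$ acts by $m^r\notin\{1,m\}$.
So it is zero by Corollary \ref{cor:weights}.
By Lemma \ref{lem:grp} (iii), $L$ is the sum of a finite group and
a divisible group $L'$.

To control the torsion of $L'$, we construct a section of $\gamma$
up to an integer. Choose smooth projective curves $C_i\subset A_i$
through the origin such that $J_i\to A_i$ is surjective.
Choose homomorphisms $A_i\to J_i$ such that $A_i\to J_i\to A_i$ is
multiplication by some $N_i\ge1$. Using \eqref{eq:RS}, we get a map
$$
 \delta:L\to K(K;J_1,\ldots,J_r)\to\CH_0(C_1\times\cdots\times C_r)\to\CH_0(A)
$$
with $\gamma\delta=N:=N_1\cdots N_r$. Therefore
$$
  L'\{\ell\}=N\cdot L'\{\ell\}\subset\gamma(\CH_0(A)\{\ell\}).
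$$
By Corollary \ref{cor:weights}, the group on the right is cofinite.
If $r\ge3$ it is finite, because $m^r\notin\{1,m,m^2\}$.
In that case the divisible group $L'\{\ell\}$ is zero.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $X$ be as in $\mathrm{(a)}$, $\mathrm{(b)}$ or $\mathrm{(c)}$
of the Introduction. Then $\CH_0(X)[n]$ is finite for every $n\ge1$, and
$$
  T(X)\simeq \Phi\oplus D\oplus\bigoplus_{\ell}(\Q_\ell/\Z_\ell)^{\oplus r_\ell}
$$
with $\Phi$ finite, $D$ a $\Q$-vector space, and all $r_\ell$ finite.
\end{theorem}
\begin{proof}
Restricting to a curve in $X$ which generates $\Alb_X$,
we see that the cokernel of the Albanese map has finite exponent.
By Mattuck's theorem,
\begin{equation}
\label{eq:Mat}
 \CH_0(X)/T(X)\simeq\Z\oplus\Z_p^{\oplus h}\oplus(\text{a finite group}),
 \qquad h:=[K:\Q_p]\dim\Alb_X.
\end{equation}
So case (b) follows from \eqref{eq:RS} and Theorem \ref{thm:som}.

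In cases (a) and (c), the groups $\CH_0(X)\{\ell\}$ and
$\CH_0(X)\otimes\Lambda$ are cofinite for every $\ell$, by
\eqref{eq:coef} and Propositions \ref{prop:ss} and \ref{prop:good}.
This proves that $\CH_0(X)[n]$ is finite.
By Lemma \ref{lem:grp} (i), \eqref{eq:SS} and \eqref{eq:Mat},
the group $T(X)/\ell$ is finite for all $\ell$ and zero for almost all $\ell$.
By Lemma \ref{lem:grp} (iii), it remains to show that the divisible group
$T(X)\otimes\Lambda$ is finite. By \eqref{eq:Mat} it is cofinite,
and we have an exact sequence
$$
 0\to V(T(X)\otimes\Lambda)\to V(\CH_0(X)\otimes\Lambda)
 \to V\bigl((\CH_0(X)/T(X))\otimes\Lambda\bigr)\to0.
$$

\sn
Case (a). By Beauville's decomposition \cite{Bea86},
the operator $\prod_{s=2}^{\dim X}([m]_*-m^s)$ kills $T(X)\otimes\Q$.
Hence it kills $T(X)\otimes\Lambda$.
It is invertible on the middle term by Corollary \ref{cor:weights}.
So the first term is zero.

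\sn
Case (c). The last term has dimension $1$ if $\ell\ne p$,
and $1+h$ if $\ell=p$.
By Proposition \ref{prop:good}, the middle term is a subquotient of
$VH^{2d}_\et(\cX,\Lambda(d))$.
By (F1) and (F4), this space has dimension at most $1$ if $\ell\ne p$,
and at most $1+\dim_{\Q_p}H^d(X,\Omega_X^{d-1})=1+h$ if $\ell=p$.
So the first term is again zero.
\end{proof}

Every abelian variety acquires split semistable reduction over a finite extension.
This gives the following statements with no hypothesis on the reduction.

\begin{corollary}
\label{cor:any}
Let $A,A_1,\ldots,A_r$ be arbitrary abelian varieties over $K$.

\sn
$\mathrm{(i)}$ The group $\CH_0(A)[n]$ is finite for $n$ prime to $p$,
and $p^a\CH_0(A)\{p\}$ is cofinite for some $a\ge0$.

\sn
$\mathrm{(ii)}$ For $r\ge3$, the group $K(K;A_1,\ldots,A_r)$ is the direct sum of
a group of finite exponent and a $\Q$-vector space.
\end{corollary}
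\begin{proof}
Choose an extension $K'/K$, of degree $N$, over which the reduction is split
semistable. Restriction followed by the norm is multiplication by $N$.
So $N\cdot\CH_0(A)\{\ell\}$ is cofinite for all $\ell$.
Together with \eqref{eq:SS} and Lemma \ref{lem:grp} (ii), this gives (i).
In the same way, Theorem \ref{thm:som} shows that the torsion subgroup of
$K(K;A_1,\ldots,A_r)$ has finite exponent and that the quotient by it is divisible.
Such an extension splits.
\end{proof}

Here are two examples. Let $X=E_1\times\cdots\times E_d$ be a product of
elliptic curves with good or split multiplicative reduction,
any number of which may be supersingular. Then
$$
 T(X)\simeq\bigoplus_{i<j}T(E_i\times E_j)\oplus(\text{a finite group})
 \oplus(\text{a $\Q$-vector space}).
$$
Next, let $\varpi$ be a uniformizer of $K$, let $e$ be prime to $p$,
and let $f\in\O_K[x_0,\ldots,x_{d+1}]$ be any form of degree $e$.
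The hypersurface
$$
  x_0^e+\cdots+x_{d+1}^e+\varpi f=0
$$
reduces to a Fermat hypersurface, so it belongs to case (c) by \cite{Sou84}.
Thus $\CH_0(X)[n]$ is finite, for all $n$, on a nonempty $p$-adic open set of
hypersurfaces of degree $e$ in every dimension.

\appendix

\section{Approximation in the Milnor $K$-groups}
Weak approximation for a field $k_0$ lets us cut off a symbol at finitely many
places of $k_0$, provided that one of its entries lies in $k_0$.
We show that no such entry is needed when the length of the symbol exceeds
the transcendence degree.

Let $k_0$ be a field of characteristic $0$, with non-archimedean absolute values
$|\ |_1,\ldots,|\ |_r$ and completions $k_1,\ldots,k_r$.
Suppose that $T\in k_0^\times$ satisfies $|T|_1<1$ and $|T|_i>1$ for $i\ge2$.
Let $F/k_0$ be finitely generated of transcendence degree $e$,
and let $F_i$ be the total ring of fractions of $F\otimes_{k_0}k_i$.

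\begin{lemma}
\label{lem:cut}
Assume Theorem \ref{thm:lg} in transcendence degree $e$, and let $t>e$.
For every $\xi\in K^M_t(F)/\ell$ there is $\xi'\in K^M_t(F)/\ell$
which equals $\xi$ over $F_1$ and vanishes over $F_i$ for $i\ge2$.
\end{lemma}
\begin{proof}
Call $\xi$ \emph{good} if such a $\xi'$ exists.
Good classes form a subgroup. The norm of a good class from a finite
extension of $F$ is good, because norms commute with base change.
A symbol with an entry $c\in k_0^\times$ is good:
replace $c$ by $(c+T^N)/(1+T^N)$ with $N$ large.

\sn
\emph{Step 1. A normal form.}
Let $\Delta^t$ be the simplex $x_0+\cdots+x_t=1$, with vertices
$v_0,\ldots,v_t$.
The isomorphism $\CH^t(F,t)\simeq K^M_t(F)$ of Nesterenko and Suslin \cite{NS89}
sends a closed point $x\in\Delta^t_F$ outside the faces to the norm of
$\{-x_0/x_t,\ldots,-x_{t-1}/x_t\}$.
Let $Z$ be a projective model of $F/k_0$.
By Bloch's moving lemma \cite{Blo94}, every class in $\CH^t(F,t)$
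is represented by the generic fiber of a codimension $t$ cycle on
$Z\times\Delta^t$ which meets the faces properly.
The components of this cycle have dimension $e<t$, so they miss
$Z\times\{v_a\}$ for all $a$.
Their images in $\Delta^t_{k_0}$ are closed, because $Z$ is proper.

Replacing $F$ by a finite extension, we may therefore assume that
$\xi$ is the symbol of a point $x\in\Delta^t(F)$ whose closure in
$\Delta^t_{k_0}$ contains no vertex.
Then there is a homogeneous polynomial $P$ over $k_0$ with $P(x)=0$
and $P(v_a)\ne0$ for all $a$.
Replace $x_a$ by $c_ax_a/\sum_bc_bx_b$, for general $c_a\in k_0^\times$,
and rescale the variables of $P$ accordingly.
This changes $\xi$ by good classes. We may then assume that
\begin{equation}
\label{eq:P}
  P(x)=0,\qquad P(v_a)\neq0,\qquad P(v_a-v_b)\ne0\quad(a\ne b),
\end{equation}
and that the sums $S_j:=x_0+\cdots+x_j$ are nonzero.

Modulo symbols with an entry $-1$, the symbols are alternating, and
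$\xi\equiv\pm\{x_1/x_0,\ldots,x_t/x_0\}$.
The Steinberg relation gives $\{x_1/x_0,S_1/x_0\}\equiv0$.
So $\xi\equiv\pm\{x_1/x_0,x_2/S_1,\ldots,x_t/S_1\}$.
Repeating this, we may assume that
$$
  \xi=\{u_1,\ldots,u_t\},\qquad u_j:=-S_{j-1}/x_j.
$$

\sn
\emph{Step 2. The class $\xi'$.}
Put $\lambda_j=T^{N_j}$ with $0\ll N_1\ll\cdots\ll N_t$, and
$$
 u_j':=-\frac{S_{j-1}+\lambda_j}{x_j-\lambda_j},\qquad
 h_j:=\frac{u_j}{u'_j}=\frac{1-\lambda_j/x_j}{1+\lambda_j/S_{j-1}}.
$$
Then $\xi=\{h_1,\ldots,h_t\}+\xi'$, where
$$
 \xi':=\sum_{j=1}^t\xi_j,\qquad
 \xi_j:=\{h_1,\ldots,h_{j-1},u'_j,u_{j+1},\ldots,u_t\}.
$$
We show that $\{h_1,\ldots,h_t\}$ vanishes over $F_1$,
and that each $\xi_j$ vanishes over $F_i$ for $i\ge2$.

Fix $\ve>0$ with $\ve<|\ell|_i^2$ for all $i$.
Take a factor of $F_i$, and a projective model $Z_i$ of it over $k_i$ on which
all the above functions extend to morphisms to $\PP^1$.
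Suppose that, at every point $y\in Z_i^\an$, some entry $f$ of a given symbol
satisfies $|f(y)-1|\le\ve$. Then $f$ is an $\ell$-th power in $\O_y$
by Hensel's lemma, so the symbol vanishes by Theorem \ref{thm:lg}.
The condition on $y$ is closed. It is therefore enough to check it on the dense
subset where all the functions are defined and nonzero.
We suppose that it fails at such a point, and contradict \eqref{eq:P}.

If $|h_s-1|>\ve$, then $\min(|S_{s-1}|,|x_s|)\le|\lambda_s|/\ve$.
We also use the following observation, for $\rho>0$ and $0\le j\le t$.

\sn
$(*)$ \emph{If $\min(|S_{s-1}|,|x_s|)\le\rho$ for $1\le s\le j$,
then at most one of $x_0,\ldots,x_j$ has absolute value $>\rho$.}

\sn
Indeed, if $a<s$ were the first two such indices,
we would have $|S_{s-1}|=|x_a|>\rho$ and $|x_s|>\rho$.

\sn
\emph{Step 3. Over $F_1$.}
Suppose that $|h_s-1|>\ve$ for all $s$.
By $(*)$, all but one of the $x_a$ have absolute value
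at most $|\lambda_1|/\ve$.
Since $S_t=1$, the point $x$ is within this distance of a vertex.
For $N_1$ large this contradicts \eqref{eq:P}.

\sn
\emph{Step 4. Over $F_i$ with $i\ge2$.}
Suppose that every entry of $\xi_j$ is at distance $>\ve$ from $1$.
We have $u_s-1=-S_s/x_s$ and $u'_j-1=-S_j/(x_j-\lambda_j)$.
Starting from $S_t=1$, descending induction on $s$ gives
$$
  |x_s|\le\ve^{-t}\quad(s>j),\qquad |x_j-\lambda_j|\le\ve^{-t}.
$$
Put $\rho=\max(\ve^{-t},|\lambda_{j-1}|/\ve)$, with $\lambda_0:=1$.
By $(*)$ there is $a<j$ such that $|x_s|\le\rho$ for all $s\ne a,j$.
Since $S_t=1$, we also have $|x_a+\lambda_j|\le\rho$.
Thus the zero $x/\lambda_j$ of $P$ is within distance $\rho/|\lambda_j|$
of $v_j-v_a$. For $N_j$ large compared with $N_{j-1}$,
this contradicts \eqref{eq:P}.

The lower bounds on the $N_j$ in Steps 3 and 4 depend only on $P$, $T$ and $\ve$,
and not on the point $y$. Hence $\xi$ is good.
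\end{proof}

\end{document}
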